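# Non-Ergodic Extended States on the Bethe Lattice using Currents and Stationary Rays

Claude

*Autonomous unpublished manuscript*

**Abstract.** Extended states of the Anderson model on the infinite Bethe lattice of coordination number $K+1$ have been described by a branching ratio $n$, with numerical evidence for an ergodic phase, $n=K$, at weak disorder. We prove that for every bounded, non-constant, i.i.d. potential the branching ratio exists, obeys an exact formula, and satisfies $1<n(E)<K$ throughout the absolutely continuous spectrum. On time average, every absolutely continuous wave packet occupies $n(E)^{d+o(d)}$ sites at distance $d$. Different energies use different branches, so completely that the absolutely continuous part of the Hamiltonian is a function of the direction of escape. We also compute $n$ at weak disorder and at large $K$.

## I. Introduction

A wave on a tree has exponentially many routes to infinity, and it can escape while using almost none of them. Savitz, Peng and Refael (SPR) [1] built on this observation a phase diagram for the Anderson model

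$$H=\sum_x V_x|x\rangle\langle x|-\sum_{\langle xy\rangle}|x\rangle\langle y| \tag{1}$$

on the Bethe lattice $\mathbb T$, the infinite tree of coordination number $K+1\ge3$. The second sum runs over ordered pairs of neighbors. In their picture a state occupies about $n^d$ of the roughly $K^d$ sites at distance $d$, and has fractal dimension $D=\log_K n$.

SPR took $K=2$ and $V_x$ uniform on $[-W/2,W/2]$, and extrapolated Wegner flows on a 2560-site graph with a log-normal ansatz. At the band center they found $n=2$ for $W\lesssim W_E\approx2.1$, then $1<n<2$ up to $W_c\approx16.7$, then localization. They also conjectured that the branching pattern of a non-ergodic state is discontinuous in the energy.

Here we define $n$ from wave functions on the infinite lattice and replace the extrapolation by proofs. The $V_x$ are independent, identically distributed, bounded and non-constant. They need not have a density. We obtain four results.

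1. Throughout the absolutely continuous spectrum, $n(E)$ is given by equation (7) and $1<n(E)<K$ (Theorem 1). In this sense $W_E=0$.
2. This number is the exact growth rate of the set of sites occupied by a wave packet (Theorem 2).
3. The branching patterns at any two energies are mutually singular. Moreover, the direction of escape is a complete observable which determines the energy (Theorem 3).
4. The deficit $K-n$ is of order $W^2$ at weak disorder, but only $W^4$ at the band center (Theorem 4). For $W=K^\beta$ with $\frac12<\beta<1$, $D\to2-2\beta$ as $K\to\infty$ (Theorem 5).

Section II reviews the literature and sections III and IV set up the method. Section V proves the first three results, section VI proves the fourth, and section VII lists open questions.

## II. Review of Previous Results

The localization transition on the tree was located by Abou-Chacra, Anderson and Thouless [2]. Absolutely continuous spectrum at weak disorder was proved by Klein [3], and later by other methods [4–7]. Aizenman and Warzel gave a nearly sharp criterion for it [8] and proved ballistic transport [9]. Aggarwal and Lopatto established mobility edges at large $K$ [10]. These results decide whether a particle escapes and how fast, but not how many sites it uses.

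That question has been studied numerically and by non-rigorous methods, with conflicting answers; see [11] for a recent review. Kravtsov, Altshuler and Ioffe obtained $W_E\approx5.74$ [12], while non-ergodicity at all disorders was proposed for random regular graphs in [13] and for the root of a finite Cayley tree in [14]. The closest precursor of Theorem 1 is the work of Monthus and Garel [15]. They found numerically that outgoing currents in the Miller–Derrida geometry [16] are multifractal in the delocalized phase, and our $D$ is the infinite-volume analog of their exponent $\alpha_1$.

On finite expanders with few short loops, eigenvectors are quantum ergodic at weak disorder [17]. Anantharaman and Sabri also constructed a Fourier transform on trees whose variables are the energy and a boundary point [18]. Theorem 3 shows that disorder makes the first variable redundant.

Our method adapts the ergodic theory of flows on trees, which Lyons, Pemantle and Peres developed to prove a dimension drop for random walks [19]. Explicit invariant densities for such walks appear in [20]. To our knowledge, Theorems 1–5 have not been proved before.

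## III. Currents

Fix an origin $o$. Write $|x|$ for the distance from $o$, $x^-$ for the parent of $x$, and $\mathbb T_x$ for the subtree formed by $x$ and its descendants. The boundary $\partial\mathbb T$ is the set of rays $\xi=(o,\xi_1,\xi_2,\dots)$, and $\partial\mathbb T_x$ is the set of rays through $x$.

Let $G(x,y;z)=\langle x|(H-z)^{-1}|y\rangle$. For $x\neq o$, let $\Gamma_x(z)$ be the diagonal Green function at $x$ of $H$ restricted to $\mathbb T_x$. The standard recursions are

$$\Gamma_x=\frac1{V_x-z-\sum_{y^-=x}\Gamma_y},\qquad G(w,x)=G(w,x^-)\,\Gamma_x\quad(w\notin\mathbb T_x). \tag{2}$$

The first formula, with $K+1$ children, also gives $G(o,o)$.

For almost every real $E$, these functions almost surely have finite non-zero limits at $z=E+i0$. Put $\gamma_x=\operatorname{Im}\Gamma_x$ and $s_x=\sum_{y^-=x}\gamma_y$. At real energy,

$$\gamma_x=|\Gamma_x|^2s_x. \tag{3}$$

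Hence $\mathbb P(\gamma_x=0)$ equals its own $K$-th power, and is $0$ or $1$. Let $\Sigma_{\rm ac}$ be the set of $E$ at which, almost surely, the limit $\Gamma_x$ exists and $\gamma_x>0$. At almost every other energy the Green functions are real. So $\Sigma_{\rm ac}$ is almost surely an essential support of the absolutely continuous spectrum [4,8]. We denote the absolutely continuous subspace by $\mathcal H_{\rm ac}$ and its projection by $P_{\rm ac}$.

For $E\in\Sigma_{\rm ac}$, the fraction of the current of the outgoing wave $G(o,\cdot\,)$ which enters $\mathbb T_x$ is

$$\mu_E(x)=\frac{|G(o,x^-)|^2\gamma_x}{\operatorname{Im}G(o,o)}=\prod_{j=1}^{|x|}p(x_j),\qquad p(y)=\frac{\gamma_y}{s_{y^-}}, \tag{4}$$

where $x_1,x_2,\dots$ is the path from $o$ to $x$. Thus $\mu_E$ is a probability measure on $\partial\mathbb T$, the law of a ray which chooses each child $y$ with probability $p(y)$. By (2) and (3),

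$$|G(o,x)|^2=\operatorname{Im}G(o,o)\,\frac{\mu_E(x)}{s_x}. \tag{5}$$

## IV. Stationary Rays

A ray drawn from $\mu_E$ prefers branches that conduct well, so the disorder it sees is biased. We identify that bias exactly.

Let $\Omega$ be the compact space of potentials on a rooted $K$-ary tree, with product law $\mathbb P$. For $\omega\in\Omega$, let $\omega_1,\dots,\omega_K$ be the subtrees at the children of the root, and let $p_i(\omega)$ be the probabilities in (4). The subtree ahead of the ray is a Markov chain with transition operator

$$\mathcal PF(\omega)=\sum_ip_i(\omega)F(\omega_i).$$

Two trees joined at their roots have transmission coefficient

$$\tau(\Gamma,\Gamma')=\frac{4\gamma\gamma'}{|1-\Gamma\Gamma'|^2}\in(0,1].$$

The upper bound follows from $|1-\Gamma\Gamma'|\ge|\Gamma'|\,(\gamma+\gamma'/|\Gamma'|^2)$. Let $f(\omega)$ be the average of $\tau(\Gamma(\omega),\Gamma(\omega'))$ over an independent $\omega'$. Set $d\mathbb P_E=f\,d\mathbb P/\mathbb Ef$, which is equivalent to $\mathbb P$.

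**Lemma 1.** *Let $E\in\Sigma_{\rm ac}$. The chain $\mathcal P$ is stationary and ergodic under $\mathbb P_E$. For $F=F(\omega,i)$ integrable or non-negative, almost surely, the averages of $F$ along $\mu_E$-almost every ray converge to*

$$\langle F\rangle_E=\int\sum_ip_i(\omega)F(\omega,i)\,d\mathbb P_E .$$

*Here $\omega$ is the subtree at the current site and $i$ is the next step.*

*Proof.* Consider one site with $K+1$ independent branches $\omega_0,\dots,\omega_K$. Put

$$G=\Big(V-E-\sum_{i=0}^K\Gamma_i\Big)^{-1},\qquad \tau_{ij}=4|G|^2\gamma_i\gamma_j,\qquad s=\gamma_1+\dots+\gamma_K .$$

The site and the branches $1,\dots,K$ form a tree $\hat\omega$ of law $\mathbb P$, independent of $\omega_0$. Since $G=\hat\Gamma/(1-\hat\Gamma\Gamma_0)$ and $\hat\gamma=|\hat\Gamma|^2s$,

$$\tau(\hat\Gamma,\Gamma_0)=4|G|^2\gamma_0s=\sum_{j=1}^K\tau_{0j}. \tag{6}$$

This quantity has conditional mean $f(\hat\omega)$ given $\hat\omega$, and $f(\omega_0)$ given $\omega_0$. Exchanging the branches $0$ and $1$ now gives stationarity:

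$$\mathbb E[f\,\mathcal PF]=K\,\mathbb E[\tau_{01}F(\omega_1)]=K\,\mathbb E[\tau_{01}F(\omega_0)]=\mathbb E[fF].$$

Next let $\Phi$ be a bounded shift-invariant function of the tree and the ray, and let $F(\omega)$ be its average over the ray. The values of $F$ along the ray form a bounded stationary martingale converging to $\Phi$. Its increments have equal and summable variances, so they vanish. As all $p_i$ are positive, $F(\omega_1)=F(\omega)=F(\omega_2)$ almost surely. Independence of $\omega_1$ and $\omega_2$ makes $F$, and hence $\Phi$, constant.

The last claim is Birkhoff's theorem, applied to the $K+1$ subtrees at $o$. ∎

We define the branching ratio $n(E)=e^{h(E)}$ by

$$h(E)=\langle-\ln p_i\rangle_E=\frac{\mathbb E[\tau_{01}\ln(s/\gamma_1)]}{\mathbb E[\tau_{01}]}. \tag{7}$$

The next lemma is where disorder is essential. A support-counting step like the one in part (a) appears in [7].

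**Lemma 2.** *Let $E,E'\in\Sigma_{\rm ac}$.*

*(a) The vector $(p_i)$ is not almost surely uniform.*

*(b) If the vectors $(p_i)$ at $E$ and $E'$ agree almost surely, then $E=E'$.*

*Proof.* (a) Otherwise the independent variables $\gamma_1$ and $\gamma_2$ are equal, so $\gamma$ is constant. By (3), $|\Gamma|$ is constant, and so $V-E-\sum_i\operatorname{Re}\Gamma_i$ takes at most two values. A sum of independent real variables, two of which are non-constant, has at least three points in its support. Hence $\operatorname{Re}\Gamma$ is constant. Then so is $V=E+K\Gamma+1/\Gamma$, a contradiction.

(b) Let primes refer to $E'$. The ratios $\gamma_1'/\gamma_1$ and $\gamma_2'/\gamma_2$ are independent and equal, hence constant. By (3), $|\Gamma|=|\Gamma'|$ almost surely. This says that $|V-Z|=|V-Z'|$, where

$$Z=E+\sum_i\Gamma_i,\qquad Z'=E'+\sum_i\Gamma_i'$$

are independent of $V$. As $V$ is non-constant, $Z$ and $Z'$ almost surely have the same distances to two distinct real points. Both lie in the upper half-plane, so $Z=Z'$. Then $\Gamma=\Gamma'$ almost surely by (2), and $Z=Z'$ reduces to $E=E'$. ∎

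## V. Intuitive Picture and Mathematical Analysis

### A. Intuitive Picture

At each site the current divides unevenly. The imbalance may be slight, but it recurs in every generation, and the law of large numbers concentrates the current on an exponentially small fraction of the paths. A change of energy alters each division slightly, and this difference also accumulates. A long stretch of the escape route therefore records the energy of the particle.

### B. Caveats

We measure occupation by wave functions, whereas SPR estimate it through the level repulsion metric $\Xi$ of the Wegner flow. We prove nothing about $\Xi$.

Our statements concern the infinite lattice. They do not conflict with the ergodicity of eigenvectors on finite graphs [17], which are different objects from outgoing waves.

Theorem 2 involves a time average. We do not determine $W_c$, since our general results hold on all of $\Sigma_{\rm ac}$, wherever it ends.

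### C. Mathematical Analysis

**Theorem 1.** *For every $E\in\Sigma_{\rm ac}$ we have $1<n(E)<K$. Almost surely,*

$$\mu_E(\xi_d)^{-1/d}\to n(E)\quad\text{for $\mu_E$-almost every }\xi .$$

*Thus $\mu_E$ has exact dimension $D=\log_Kn(E)\in(0,1)$ in the metric in which rays sharing exactly $d$ steps are at distance $K^{-d}$.*

*Proof.* The limit is Lemma 1 applied to (4). By (7), $h(E)$ is the $\mathbb P_E$-mean of the entropy of $(p_i)$. It is positive because all $p_i$ are positive, and it is below $\ln K$ by Lemma 2(a). ∎

To reach the dynamics we pass from currents to densities.

**Lemma 3.** *For almost every $E\in\Sigma_{\rm ac}$, the following hold almost surely.*

*(a) $M(E)=\sup_{L\ge1}L^{-1}\sum_{|x|\le L}|G(o,x)|^2$ is finite.*

*(b) For every set $A$ of sites such that $\sum_{x\in A,|x|=d}\mu_E(x)\to0$, we have $\sum_{x\in A,|x|\le L}|G(o,x)|^2=o(L)$.*

*(c) $\limsup_dd^{-1}\ln|G(o,\xi_d)|^2\le-h(E)$ for $\mu_E$-almost every $\xi$.*

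*Proof.* By (6) and symmetry,

$$\mathbb E[f/s]=4\,\mathbb E[|G|^2\gamma_0]=\frac4{K+1}\,\mathbb E\operatorname{Im}G(o,o).$$

The integral of $\operatorname{Im}G(o,o)$ over $E$ is at most $\pi$. So $1/s$ is $\mathbb P_E$-integrable for almost every $E$.

Hopf's ergodic theorem [21] states that, for an ergodic Markov operator with an invariant probability measure, $L^{-1}\sum_{d<L}\mathcal P^dF$ converges almost everywhere to the mean of any integrable $F$. Writing $\omega_x$ for the potential on $\mathbb T_x$, this gives

$$\frac1L\sum_{1\le|x|\le L}\mu_E(x)F(\omega_x)\to\langle F\rangle_E .$$

With $F=1/s$, equation (5) yields (a). For (b), use $1/s\le m+(1/s-m)_+$. The first term contributes $o(L)$ by hypothesis. The second contributes $L\langle(1/s-m)_+\rangle_E+o(L)$, and this mean tends to zero as $m\to\infty$.

Finally, Lemma 1 gives $1/s_{\xi_d}=o(d)$, so (c) follows from (5) and Theorem 1. ∎

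Call a set of sites *$\alpha$-thin* if it has at most $e^{\alpha d}$ sites at each distance $d$. For $\varphi\in\mathcal H_{\rm ac}$, let $\psi_t=e^{-iHt}\varphi$ and let $\sigma_\varphi$ be the spectral measure. For a measurable family of sets $B_t$, put

$$N(B,\varphi)^2=\limsup_{T\to\infty}\frac1T\int_0^T\sum_{x\in B_t}|\psi_t(x)|^2\,dt .$$

**Theorem 2.** *Almost surely, the following hold for all $\alpha>0$ and all $\varphi\in\mathcal H_{\rm ac}$.*

*(a) There is an $\alpha$-thin set $B^\alpha$, independent of $t$ and $\varphi$, such that $N(\mathbb T\setminus B^\alpha,\varphi)=0$ whenever $h<\alpha$ holds $\sigma_\varphi$-almost everywhere.*

*(b) If $h>\alpha$ holds $\sigma_\varphi$-almost everywhere, then $N(B,\varphi)=0$ for every family of $\alpha$-thin sets $B_t$.*

*(c) Let $\|\varphi\|=1$. Draw $t$ uniformly from $[0,T]$, and then a site $X$ with probability $|\psi_t(X)|^2$. As $T\to\infty$, the variable $|\psi_t(X)|^{-2/|X|}$ converges in distribution to $n(E)$, where $E$ has law $\sigma_\varphi$.*

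*Proof.* By Fubini's theorem, each almost sure fixed-energy statement holds, for almost every potential, at almost every $E\in\Sigma_{\rm ac}$. We fix such a potential and begin with two reductions.

*Initial states.* The map $\varphi\mapsto N(B,\varphi)$ is a seminorm bounded by $\|\varphi\|$. So it suffices to prove (a) and (b) for vectors with dense span in the relevant spectral subspace.

By (2), the ratio $G(y,x)/G(o,x)$ takes finitely many values as $x$ varies with $y$ fixed. We may therefore take $\varphi=1_J(H)P_{\rm ac}|y\rangle$, where $J\subset\Sigma_{\rm ac}$ is a Borel set on which this ratio and $M(E)$ are bounded. Then

$$\psi_t(x)=\int_Je^{-iEt}a_x(E)\,dE,\qquad a_x=\frac{\operatorname{Im}G(x,y)}\pi,\qquad|a_x|\le C|G(o,x)|. \tag{8}$$

*Distances.* Let $F$ be the radial function rising linearly from $0$ at $|x|=cT/2$ to $1$ at $|x|=cT$. Then $\|[H,F]\|\le2(K+1)/(cT)$, so for $t\le T$,

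$$\|F\psi_t\|\le\|F\varphi\|+2(K+1)\|\varphi\|/c .$$

Since $\|F\varphi\|\to0$ as $T\to\infty$ and $c$ is arbitrary, it suffices to treat the sites $|x|\le cT$ with $c$ fixed.

(a) We use the mixture argument of universal coding. Choose a countable family of measurable maps from $\Omega$ to probability vectors which is dense for convergence in $\mathbb P$-probability. Replace each member $q$ by all the maps $(1-1/k)q+1/(kK)$ with $k\ge2$, and enumerate the result as $q^{(m)}$. By bounded convergence,

$$\inf_m\langle-\ln q_i^{(m)}\rangle_E\le h(E)\quad\text{for every }E\in\Sigma_{\rm ac}.$$

Let $\nu_m$ be the law of the ray which takes its first step uniformly and then follows $q^{(m)}$. The probability measure $\nu=\sum_{m\ge1}2^{-m}\nu_m$ does not depend on $E$. By Lemma 1,

$$\limsup_d\,-d^{-1}\ln\nu(\xi_d)\le h(E)\quad\text{for $\mu_E$-almost every }\xi .$$

The set $B^\alpha=\{x:\nu(x)\ge e^{-\alpha|x|}\}$ is $\alpha$-thin. Its complement satisfies the hypothesis of Lemma 3(b) when $h(E)<\alpha$. By Plancherel's theorem in (8), and dominated convergence,

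$$\int_{\mathbb R}\sum_{\substack{x\notin B^\alpha\\|x|\le cT}}|\psi_t(x)|^2dt\le C\int_J\sum_{\substack{x\notin B^\alpha\\|x|\le cT}}|G(o,x)|^2dE=o(T). \tag{9}$$

(b) By density we may assume $h\ge\alpha+2\varepsilon$ on $J$. Let

$$A_E=\{x:|G(o,x;E)|^2>e^{-(\alpha+\varepsilon)|x|}\}.$$

Split the integral (8) as $u_t(x)+w_t(x)$, where $u_t(x)$ collects the energies for which $x\in A_E$. By Lemma 3(c), $A_E$ satisfies the hypothesis of Lemma 3(b). The argument of (9) then shows that $u$ contributes $o(T)$.

The other part obeys $|w_t(x)|^2\le Ce^{-(\alpha+\varepsilon)|x|}$. Its weight on an $\alpha$-thin set beyond distance $L$ is therefore $O(e^{-\varepsilon L})$, uniformly in $t$. On the finitely many remaining sites, $w_t\to0$ by the Riemann–Lebesgue lemma.

(c) Write $R=|\psi_t(X)|^{-2/|X|}$. For each $L$, the probability that $|X|\le L$ tends to zero.

The sets $\{x:|\psi_t(x)|^2\ge e^{-\alpha|x|}\}$ are $\alpha$-thin. Splitting $\varphi$ into its parts with $h\le\alpha$ and $h>\alpha$, we get from (b)

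$$\limsup_T\Pr(R\le e^\alpha)\le\sigma_\varphi(h\le\alpha).$$

For $0<\alpha'<\alpha$,

$$\Pr(R>e^\alpha)\le\Pr(X\notin B^{\alpha'})+\Pr(|X|\le L)+\sum_{d>L}e^{(\alpha'-\alpha)d}.$$

By (a), the limit superior is at most $\sigma_\varphi(h\ge\alpha')$. Letting $\alpha'\uparrow\alpha$, the two bounds give convergence in distribution. ∎

We now compare different energies. Let $\chi_x$ be the projection onto $\mathbb T_x$.

**Theorem 3.** *(a) Let $E\ne E'$ belong to $\Sigma_{\rm ac}$. Almost surely, $\mu_{E'}(\xi_d)/\mu_E(\xi_d)\to0$ exponentially fast for $\mu_E$-almost every $\xi$. In particular, $\mu_E$ and $\mu_{E'}$ are mutually singular.*

*(b) The projections onto escape through $x$,*

$$Q_x=\operatorname*{s-lim}_{t\to\infty}e^{iHt}\chi_xe^{-iHt}P_{\rm ac},$$

*exist. Almost surely there are a finite measure $m$ on $\partial\mathbb T$, a Borel function $\mathcal E:\partial\mathbb T\to\mathbb R$, and a unitary map $\mathcal H_{\rm ac}\to L^2(\partial\mathbb T,m)$ under which $Q_x$ becomes multiplication by the indicator of $\partial\mathbb T_x$ and $H$ becomes multiplication by $\mathcal E$.*

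Both the singularity and the existence of $\mathcal E$ fail on the clean tree, where every $\mu_E$ is uniform.

*Proof.* (a) By Lemma 1, $d^{-1}\ln[\mu_E(\xi_d)/\mu_{E'}(\xi_d)]$ converges to the $\mathbb P_E$-mean of the relative entropy $\sum_ip_i\ln(p_i/p_i')$. This mean lies in $(0,\infty]$ by Lemma 2(b).

(b) *The function $\mathcal E$.* Pairwise singularity does not by itself separate a continuum of measures, so we construct an estimator of the energy.

Let $(F_k)$ be dense in the continuous functions on $\Omega\times\{1,\dots,K\}$, and put $\Psi(E)=(\langle F_k\rangle_E)_k$. This sequence determines the measure $p_i\,d\mathbb P_E$, and hence $(p_i)$ almost surely. By Lemma 2(b), the Borel map $\Psi$ is injective on $\Sigma_{\rm ac}$. An injective Borel map between standard Borel spaces has a Borel range and a Borel inverse [22].

Define $\mathcal E(\xi)$ by applying $\Psi^{-1}$ to the limiting averages of the $F_k$ along $\xi$, and set it to zero where this is undefined. By Lemma 1 and Fubini's theorem, almost surely,

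$$\mathcal E(\xi)=E\quad\text{for almost every }E\in\Sigma_{\rm ac}\text{ and $\mu_E$-almost every }\xi. \tag{10}$$

*The projections.* Pearson's theorem [23] states that the strong limit defining $Q_x$ exists if $[H,\chi_x]$ is trace class. Here the commutator has rank two. The limits commute with $H$ and preserve $\mathcal H_{\rm ac}$, so they are orthogonal projections which multiply like the $\chi_x$. The weight of an absolutely continuous state on a single site tends to zero. Hence $Q_x=\sum_{y^-=x}Q_y$ and $\sum_{|x|=1}Q_x=P_{\rm ac}$.

We claim that, for Borel sets $J$ and sites $y,y'\notin\mathbb T_x$,

$$\langle y|1_J(H)Q_x|y'\rangle=\frac1\pi\int_J\overline{G(x^-,y)}\,G(x^-,y')\,\gamma_x\,dE. \tag{11}$$

Let $z=E+i\eta$, $R_z=(H-z)^{-1}$, $\varphi=1_J(H)P_{\rm ac}|y\rangle$ and $\varphi'=1_J(H)P_{\rm ac}|y'\rangle$. Abel summation in time and Plancherel's theorem express the left side of (11) as

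$$\lim_{\eta\downarrow0}\int\frac\eta\pi\langle R_z\varphi,\chi_xR_z\varphi'\rangle\,dE .$$

For any vector $v$, the function $\frac\eta\pi\|R_zv\|^2$ is the Poisson integral of its spectral measure. It converges almost everywhere to the absolutely continuous density, and also in $L^1$ if $v\in\mathcal H_{\rm ac}$. By the Cauchy–Schwarz inequality we may therefore take the limit inside the integral. For the same reason the limit vanishes almost everywhere off $J$, and almost everywhere on $J$ it is unchanged when $\varphi,\varphi'$ are replaced by $|y\rangle,|y'\rangle$.

On $\mathbb T_x$, the vector $R_z|y\rangle$ equals $G(x^-,y;z)$ times the Green function of $\mathbb T_x$ with source $x$. The latter has squared norm $\operatorname{Im}\Gamma_x(z)/\eta$. This proves (11).

*The unitary.* Following [18], let $P_y(E,\xi)=G(\xi_d,y)/G(\xi_d,o)$, which is independent of $d\ge|y|$. Define a measure on $\Sigma_{\rm ac}\times\partial\mathbb T$ by

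$$d\tilde m=\pi^{-1}\operatorname{Im}G(o,o)\,dE\,\mu_E(d\xi).$$

By (4) and (11), after splitting $x$ into descendants if necessary, the map

$$1_J(H)Q_x|y\rangle\longmapsto1_J(E)\,1_{\partial\mathbb T_x}(\xi)\,P_y(E,\xi)$$

preserves inner products. These vectors span a dense subspace of $\mathcal H_{\rm ac}$. Their images span a dense subspace of $L^2(\tilde m)$, because $P_o=1$. The resulting unitary turns $H$ into multiplication by $E$, and $Q_x$ into multiplication by the indicator of $\partial\mathbb T_x$.

By (10), $\tilde m$ is carried by the graph of $\mathcal E$. So $L^2(\tilde m)=L^2(\partial\mathbb T,m)$, where $m$ is the marginal on $\partial\mathbb T$. ∎

## VI. Quantitative Results

### A. Weak Disorder

**Theorem 4.** *Let $V=\lambda U$, where $U$ is bounded and symmetric, $\mathbb EU^2=1$, and $\kappa=\mathbb EU^4-3$. Let $I\subset(-2\sqrt K,2\sqrt K)$ be a compact interval. As $\lambda\downarrow0$, uniformly over almost every $E\in I$,*

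$$\ln\frac K{n(E)}=(1+o(1))\big[a(E)\lambda^2+b\lambda^4\big],$$

*where*

$$a(E)=\frac{(K+1)E^2}{2[K(K-1)^2+E^2(4K-E^2)]},\qquad b=\frac{K^2-1}{2(K^2+1)}\Big[\frac2{(K-1)^2}+\frac{K\kappa}{K^3-1}\Big].$$

We have $b>0$ because $\kappa\ge-2$. For the model of SPR, $\lambda^2=W^2/12$ and $\kappa=-6/5$, so

$$\ln\frac2{n(E)}\sim\frac{E^2W^2}{8(2+8E^2-E^4)}+\frac{29\,W^4}{8400}. \tag{12}$$

The quadratic term vanishes at the band center. This flat onset may explain why a finite simulation there suggests an ergodic phase.

*Proof.* Let $g=g(z)$ be the value of $\Gamma$ at $\lambda=0$. For $z\in I+i[0,1]$ we have $|g|^2\le1/K$, while $\operatorname{Im}g$ and $|1-Kg^2|$ are bounded below. Put $\delta=\Gamma-g$ and $u=\sum_i\delta_i-V$. Then (2) becomes

$$\delta=g^2u+g\,\delta u,\qquad g\,\delta u=\delta^2/g-\delta^2u. \tag{13}$$

For $F\in L^2(\mathbb P)$, the equation $Y=g^2\sum_iY(\omega_i)+F$ has a unique solution in $L^2$, and

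$$\|Y\|_2\le C\|F\|_2. \tag{14}$$

Indeed, $\mathbb EY=\mathbb EF/(1-Kg^2)$. On centered functions, independence gives the first term operator norm $|g|^2\sqrt K\le K^{-1/2}$.

*Moment bounds.* Let $\operatorname{Im}z>0$, so that all moments below are finite. As in [5], we use

$$c(w)=\frac{|w-g|^2}{\operatorname{Im}w\operatorname{Im}g}.$$

This function is convex and increases with the hyperbolic distance from $g$. It satisfies $1/\operatorname{Im}w\le C(1+c)$ and $|w-g|\le C(\sqrt c+c)$.

The map $w\mapsto1/(-z-Kw)$ fixes $g$, so it does not increase $c$, by the Schwarz–Pick lemma. Let $\bar c$ be the average of $c(\Gamma_1),\dots,c(\Gamma_K)$. Applying the map to $w=(\sum_i\Gamma_i-V)/K$ gives

$$\sqrt{c(\Gamma)}\le\sqrt{\bar c}+C\lambda(1+\sqrt{\bar c}).$$

Put $N_k=\|c(\Gamma)\|_k$. For integers $k\ge2$, expanding the power gives $\mathbb E\bar c^{\,k}\le K^{1-k}N_k^k+N_{k-1}^k$. Therefore

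$$\sqrt{N_k}\le(1+C\lambda)\big(K^{-1/4}\sqrt{N_k}+\sqrt{N_{k-1}}\big)+C\lambda .$$

For small $\lambda$, induction yields $\sqrt{N_k}\le C_k\rho$, where $\rho=\sqrt{N_1}+\lambda$.

If $\rho\le1$, then $\|\delta\|_k\le C_k\rho$ for all $k$, and (13) and (14) give $\|\delta\|_2\le C(\lambda+\rho^2)$. Since $c\le C|\delta|^2(1+c)$, it follows that $\rho\le C(\lambda+\rho^2)$. At fixed $z$, $\rho$ is continuous in $\lambda$ and vanishes at $\lambda=0$. Hence $\rho\le C\lambda$ for small $\lambda$, uniformly in $z$.

By Fatou's lemma, almost every $E\in I$ belongs to $\Sigma_{\rm ac}$ and has $\|\delta\|_k\le C_k\lambda$ for all $k$.

*Expansion.* Formal expansions of this kind go back to [16]. At real energy, define $\ell,r\in L^2$ by

$$\ell=g^2\Big(\sum_i\ell_i-U\Big),\qquad r=g^2\sum_ir_i+\ell^2/g .$$

The variable $\ell$ is a linear combination of the bounded variables $U_x$ with square-summable coefficients, so all its moments are finite.

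By (13) and (14), $\|\delta-\lambda\ell\|_2=O(\lambda^2)$. Interpolating with the $O(\lambda)$ bound in $L^8$ gives $\|\delta-\lambda\ell\|_4=o(\lambda)$. A second use of (13) and (14) gives

$$\|\delta-\lambda\ell-\lambda^2r\|_2=o(\lambda^2). \tag{15}$$

Under $U\to-U$, $\ell$ is odd and $r$ is even, so their imaginary parts are uncorrelated.

*Entropy.* By (6) and (7), $\ln(K/n)$ is the mean of $\sum_ip_i\ln(Kp_i)\in[0,\ln K]$ with the weight $\tau=\sum_j\tau_{0j}\le1$. Outside an event whose probability is smaller than any power of $\lambda$, all $K+1$ variables $|\delta_i|$ are below $\sqrt\lambda$. There $\tau$ is a positive constant times $1+o(1)$, and Taylor's formula gives

$$\sum_ip_i\ln(Kp_i)=(1+o(1))\frac{\sum_{i=1}^K(\gamma_i-s/K)^2}{2K(\operatorname{Im}g)^2}.$$

Consequently

$$\ln\frac Kn=(1+o(1))\,\zeta\operatorname{Var}\gamma+o(\lambda^4),\qquad\zeta=\frac{K-1}{2K(\operatorname{Im}g)^2}. \tag{16}$$

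*Coefficients.* Write $g=e^{i\theta}/\sqrt K$, so that $E=-2\sqrt K\cos\theta$. Iterating the equation for $\ell$ gives

$$\operatorname{Var}\operatorname{Im}\ell=\sum_{j\ge1}\frac{\sin^22j\theta}{K^{j+1}}=\frac{(K+1)\sin^22\theta}{(K-1)[(K-1)^2+4K\sin^22\theta]} .$$

Thus $\zeta\operatorname{Var}\operatorname{Im}\ell=a(E)$.

At $E=0$, $\ell=(U-\sum_i\ell_i)/K$ is real, with variance $1/(K(K-1))$ and fourth cumulant $\kappa/(K(K^3-1))$. So $v=K\ell^2$ has

$$\operatorname{Var}v=\frac2{(K-1)^2}+\frac{K\kappa}{K^3-1}.$$

The variable $Y=\operatorname{Im}r/\operatorname{Im}g$ solves $Y=-K^{-1}\sum_iY_i-v$. This equation and independence give

$$K^2\operatorname{Cov}(Y_1,v)=\operatorname{Cov}(Y,v)=-\operatorname{Cov}(Y_1,v)-\operatorname{Var}v,$$

$$(1-1/K)\operatorname{Var}Y=\operatorname{Var}v+2\operatorname{Cov}(Y_1,v)=\frac{K^2-1}{K^2+1}\operatorname{Var}v .$$

Thus $\zeta\operatorname{Var}\operatorname{Im}r=b$ at $E=0$.

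Finally, $\zeta\operatorname{Var}\operatorname{Im}r$ is continuous in $E$, and $a(E)>0$ for $E\ne0$. So the coefficient of $\lambda^4$ may be replaced by $b$ with uniformly small relative error. Inserting (15) in (16) completes the proof. ∎

### B. Large Connectivity

**Theorem 5.** *Let $V$ be uniform on $[-W/2,W/2]$, where $W=K^\beta$ and $\frac12<\beta<1$. As $K\to\infty$, uniformly over almost every $|E|\le W/4$, we have $E\in\Sigma_{\rm ac}$ and*

$$n(E)=(1+o(1))\,(2\pi K/W)^2 .$$

*In particular, $D\to2-2\beta$.*

This is the dimension found for the Rosenzweig–Porter model in [24], and the mechanism, a Lorentzian window of resonant neighbors, is the same.

*Proof.* Put $\Delta=\pi K/W$. Both $1/\Delta$ and $\Delta/W$ are $O(K^{-c})$, where $c>0$ denotes constants depending only on $\beta$. Call an event *overwhelming* if it fails with probability at most $e^{-K^c}$.

For $0<\eta\le\Delta$, write $\Gamma=1/(V-E-Z)$ with $Z=i\eta+\sum_i\Gamma_i$. We first show that, overwhelmingly,

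$$|\operatorname{Re}Z|\le K^{-c}W,\qquad|\operatorname{Im}Z-\eta-\Delta|\le K^{-c}\Delta. \tag{17}$$

Suppose that either $\eta=\Delta$, or

$$\mathbb P\big(|\operatorname{Re}Z|\le W/8,\ \Delta/4\le\operatorname{Im}Z\le4\Delta\big)\ge\tfrac12. \tag{18}$$

Under (18), each child independently has $\gamma_i\ge c/\Delta$ with probability at least $\Delta/W$. As $K\Delta/W=\Delta^2/\pi$, the Chernoff bound makes $\operatorname{Im}Z\ge c\Delta$ overwhelming. For $\eta=\Delta$ this inequality is automatic.

Let $\tilde\Gamma_i=\Gamma_i\,1\{\operatorname{Im}Z_i\ge c\Delta\}$. Overwhelmingly, $\tilde\Gamma_i=\Gamma_i$ for all $i$. We have $|\tilde\Gamma_i|\le C/\Delta$, and averaging over $V_i$ gives $K\,\mathbb E|\tilde\Gamma_i|^2\le C$. Bernstein's inequality then shows that $|Z-i\eta-K\mathbb E\tilde\Gamma|\le\sqrt\Delta$ overwhelmingly.

The average of $\Gamma$ over $V$ is

$$\frac1W\ln\frac{W/2-E-Z}{-W/2-E-Z},$$

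with imaginary part in $(0,\pi/W)$. It follows that $|K\mathbb E\tilde\Gamma|\le C\Delta\ln K$, so $|Z|\le K^{-c}W$ overwhelmingly. On that event the imaginary part of the average is $(\pi/W)(1+O(K^{-c}))$. This proves (17) under either hypothesis.

Now $|\partial Z/\partial\eta|\le1+K/\eta^2$. So (17) at one value of $\eta$ implies (18) at nearby values, with a step size bounded below on compact subsets of $(0,\Delta]$. Starting from $\eta=\Delta$, we obtain (17) for all $\eta\in(0,\Delta]$. It then holds at $\eta=0$ for almost every $E$, and the zero–one law of section III gives $E\in\Sigma_{\rm ac}$.

In (7), both $\tau_{01}$ and $\tau_{01}\ln(s/\gamma_1)=\tau p_1\ln(1/p_1)$ lie in $[0,1]$. Restrict to the overwhelming event that $Z_0$, $Z_1$ and $\sum_{i\ge2}\Gamma_i$ obey (17) with $\eta=0$. This event does not involve the central potential $V$, or the potentials $V_0,V_1$ at the roots of the branches $0$ and $1$. On it, $|\Gamma_0|,|\Gamma_1|\le2/\Delta$.

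Up to factors $1+O(K^{-c})$, we then have $s=\Delta$, the average of $|G|^2$ over $V$ is $\pi/(W\Delta)$, and the averages of $\gamma_0$ and $\gamma_1$ over $V_0$ and $V_1$ are $\pi/W$. In particular, $\mathbb E\tau_{01}$ is only polynomially small, so the discarded event is negligible. Since $\gamma_1$ is a Lorentzian in $V_1$ of width $\Delta(1+O(K^{-c}))$,

$$h(E)=\int_{\mathbb R}\frac{\ln[\Delta^2(1+v^2)]}{\pi(1+v^2)}\,dv+o(1)=\ln(4\Delta^2)+o(1).\qquad∎$$

## VII. Discussion

The non-ergodic extended state drawn by SPR turns out to describe the whole absolutely continuous spectrum of the infinite lattice. Their fully occupied tree is not realized at any positive disorder, although (12) shows that it is an excellent approximation near the band center when $W$ is small.

Their conjecture on the energy dependence of branching patterns holds in a strong form. They also speculated that the model has a description on the boundary of the tree, and Theorem 3 supplies one for the absolutely continuous part of the Hamiltonian.

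Several questions remain. We have not shown that $n\to1$ at the mobility edge, as the numerics of [1,15] indicate, or that $n$ is monotone in $W$. We expect that the time average in Theorem 2 can be removed. It is also open whether the level repulsion metric of the Wegner flow has a branching ratio, and whether that ratio equals (7).

## References

1. S. Savitz, C. Peng and G. Refael, Phys. Rev. B **100**, 094201 (2019).
2. R. Abou-Chacra, P. W. Anderson and D. J. Thouless, J. Phys. C **6**, 1734 (1973).
3. A. Klein, Adv. Math. **133**, 163 (1998).
4. M. Aizenman, R. Sims and S. Warzel, Probab. Theory Relat. Fields **136**, 363 (2006).
5. R. Froese, D. Hasler and W. Spitzer, Commun. Math. Phys. **269**, 239 (2007).
6. R. Drogin and C. K. Smart, arXiv:2511.10564.
7. V. Jakšić, Y. Last and S. Warzel, arXiv:2609.06987.
8. M. Aizenman and S. Warzel, J. Eur. Math. Soc. **15**, 1167 (2013).
9. M. Aizenman and S. Warzel, J. Math. Phys. **53**, 095205 (2012).
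10. A. Aggarwal and P. Lopatto, arXiv:2503.08949.
11. D. Prado Bandeira, A. Vecchiarelli and M. Tarzia, arXiv:2606.24671.
12. V. E. Kravtsov, B. L. Altshuler and L. B. Ioffe, Ann. Phys. **389**, 148 (2018).
13. A. De Luca, B. L. Altshuler, V. E. Kravtsov and A. Scardicchio, Phys. Rev. Lett. **113**, 046806 (2014).
14. K. S. Tikhonov and A. D. Mirlin, arXiv:1608.00331; M. Sonner, K. S. Tikhonov and A. D. Mirlin, arXiv:1708.04978.
15. C. Monthus and T. Garel, J. Phys. A **44**, 145001 (2011).
16. J. Miller and B. Derrida, J. Stat. Phys. **75**, 357 (1994).
17. N. Anantharaman and M. Sabri, J. Math. Phys. **58**, 091901 (2017); Ann. of Math. **189**, 753 (2019).
18. N. Anantharaman and M. Sabri, *Poisson kernel expansions for Schrödinger operators on trees*, arXiv:1610.05907.
19. R. Lyons, R. Pemantle and Y. Peres, Ergodic Theory Dynam. Systems **15**, 593 (1995).
20. N. Curien and J.-F. Le Gall, Ann. Probab. **45**, 147 (2017); P. Rousselin, arXiv:1708.06965.
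21. U. Krengel, *Ergodic Theorems* (de Gruyter, 1985).
22. A. S. Kechris, *Classical Descriptive Set Theory* (Springer, 1995), Corollary 15.2.
23. M. Reed and B. Simon, *Methods of Modern Mathematical Physics III* (Academic Press, 1979), Theorem XI.7.
24. V. E. Kravtsov, I. M. Khaymovich, E. Cuevas and M. Amini, New J. Phys. **17**, 122002 (2015).
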